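# A shooting proof of chaos in the Lorenz equations at the classical parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, without computer assistance, that the Lorenz equations with $s=10$ and $q=8/3$ are chaotic for every $R$ between 28 and 30. Every doubly infinite sequence of 1's and 2's is realized by a solution, and the topological entropy is positive. The proof is a shooting argument in which we count turns around the stable manifolds of the nonzero equilibria.

## 1. Introduction

Lorenz [7] observed irregular solutions of

$$x'=s(y-x),\qquad y'=Rx-y-xz,\qquad z'=xy-qz\tag{1}$$

at $(s,q,R)=(10,8/3,28)$. Hastings and Troy [4, 5] showed by shooting that two conditions imply chaos. Condition A concerns the unstable manifold of the origin. Condition B concerns a whole segment of solutions, and keeps critical points of $x$ from appearing or disappearing during the shooting. Both were verified by computer at $(10,9,76)$ in [3].

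Computer assisted proofs of chaos followed at $(45,10,54)$ [8], at Lorenz's own values [2, 9], and recently at $(10,8/3,18)$ [10]. Tucker [13] proved, again by computer, that there is a strange attractor at Lorenz's values. Each of these results concerns one parameter point and a small neighborhood. Analytic results exist for limiting or unspecified parameter values [1, 12] and for a modified system [11]. As noted in [10], the proofs at explicit values have all used a computer.

We give a proof that needs no computer and covers an explicit interval containing Lorenz's value. The induction is adapted from [4], but we count something different. Let $p_0$ be the equilibrium with $x>0$. In the relevant region its stable manifold is a graph $y=y_*(x)$, $z=z_*(x)$. A solution makes a *turn* each time it passes over this curve or its mirror image. The deviation from the curve satisfies an exactly linear system, and this takes the place of Condition B. It has long been known that the last two equations of (1) are linear once $x$ is given, and these stable manifolds play a topological role in [12].

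**Theorem 1.** *Let $s=10$, $q=8/3$ and $28\le R\le30$. For every sequence $\{M_j\}_{j\in\mathbb Z}$ of 1's and 2's, (1) has a solution such that $x$ has consecutive zeros $\dots<t_j<t_{j+1}<\dots$ and the solution makes exactly $M_j$ turns in $(t_j,t_{j+1})$. These solutions can be taken in a compact invariant set, containing no equilibrium, on which the flow has positive topological entropy.*

At $R=28$ the fact of chaos was known, and what is new is the proof. For the interval as a whole we know of no earlier proof of any kind. We do not show that the chaotic set is an attractor. The arithmetic consists of multiplying polynomials of degree at most five and checking elementary inequalities. Only one loop of one solution has to be followed accurately.

## 2. Proof that there are chaotic solutions

Put $\alpha=8/3$, $\beta=52/3$, $K=10(R-1)$ and $c=\sqrt{\alpha(R-1)}$, so that $8.485<c<8.8$. In the standard variables $v=x'$ and $u=10z-x^2/2$, the equations are

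$$x'=v,\qquad v'=-11v-xW,\qquad u'=\tfrac12\beta x^2-\alpha u,\qquad W=u+\tfrac12x^2-K.\tag{2}$$

They are symmetric under $(x,v,u)\mapsto(-x,-v,u)$, and $p_0=(c,0,u_0)$ with $u_0=13c^2/4$. Let $X=x-c$, $U=u-u_0$ and $D=(x^2-c^2)/2$. Then

$$W=U+D,\qquad U'=\beta D-\alpha U,\qquad (v+11x)'=-xW.\tag{3}$$

We state four lemmas, deduce the theorem, and prove the lemmas in §§3–6.

**Lemma 1.** *The stable manifold of $p_0$ is one-dimensional. Part of it is a graph $v=v_*(x)$, $u=u_*(x)$ over an interval $[0,x_e]$, with $u_*(x_e)<0$. Both $v_*$ and $u_*-u_0$ have the sign of $c-x$.*

On the graph, $(11+dv_*/dx)v_*=-x(u_*+x^2/2-K)$. We continue $v_*$ beyond $x_e$ as a $C^1$ function and define $u_*$ there by this formula. We let $v_*$ fall so steeply that $u_*$ stays negative. For $x\ge0$ set

$$P=v-v_*(x),\qquad Q=u-u_*(x),\qquad \tau=-11-\frac{dv_*}{dx},\qquad\eta=-\frac{du_*}{dx}.$$

Then

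$$P'=\tau P-xQ,\qquad Q'=\eta P-\alpha Q,\tag{4}$$

where the second equation, and $\eta$, are used only for $x\le x_e$. A *turn* is a time at which $x>0$, $P=0$ and $Q>0$. Turns with $x<0$ are defined by symmetry.

Consider a solution with $x>0$ and $u\ge0$ that is not on the graph. By (4) the zeros of $P$ are simple, and the turns are those at which $P$ decreases. We shall use the following fact.

> (∗) If such a solution has $x>0$ for all large $t$ and makes only finitely many turns, then it tends to the origin.

Indeed, $P$ eventually has one sign, so $x$ can cross $c$ in only one direction. Thus $D$ eventually has one sign, and by (3) so does $U$. If the signs agree then $v+11x$ is monotone, and if they differ then $U$ is monotone. Solutions of (1) are bounded as $t\to\infty$, so in either case the solution converges to an equilibrium. This cannot be $p_0$, since the solution is not on the graph.

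Let $p_*$ be the point of the graph with $x=0$. Put $a=P-Q/5$ and $G_0=(a^2/0.38+Q^2)^{1/2}$. Let $\mathcal G$ be the open set of points in the plane $x=0$ at which

$$\text{(i) }\ G_0<28,\qquad\text{or}\qquad\text{(ii) }\ G_0<33.5,\quad P<0,\quad 3Q<-P.$$

**Lemma 2.** *A solution starting in $\mathcal G\setminus\{p_*\}$ makes at least three turns before $x$ can vanish again.*

Let $\gamma^+$ be the branch of the unstable manifold of the origin on which $x$ is initially positive.

**Lemma 3.** *On $\gamma^+$, $x$ has a first zero, and there is exactly one turn before it. The mirror image $g$ of the point reached at this zero lies in $\mathcal G$ and has $Q<5$.*

**Lemma 4.** *There is a compact, symmetric, positively invariant set $\mathcal T\subset\{u\ge0\}$ that contains $\gamma^+$ and meets the plane $x=0$ in a convex set. In $\mathcal T$, off the $z$-axis, consecutive zeros of $x$ are more than $0.18$ apart. A solution that has spent time $0.18$ in $\mathcal T$ cannot be on the ray $I=\{x=0,\ P=0,\ Q\ge26\}$.*

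*Proof of Theorem 1.* Let $\Pi$ be the part of $\mathcal T\setminus I$ where $x=0$ and $v>0$. For $p\in\Pi$ let $N(p)\le\infty$ be the number of turns before the next zero of $x$. If that zero exists, let $F(p)$ be the mirror image of the point reached there. By Lemma 4, $F(p)\in\Pi$. For $n\le2$ define

- $\mathcal A_n$, the set of $p$ with $N(p)=n$ for which the next zero exists;
- $\mathcal B_n$, the set of $p$ with $N(p)=n$ whose solution tends to the origin without another zero;
- $\mathcal Z_n=\{p\ne p_*:N(p)\le n\}$.

By (∗), $\mathcal Z_n$ is the union of the $\mathcal A_k$ and $\mathcal B_k$ with $k\le n$. Turns persist under small perturbations, and $\mathcal G$ is a neighborhood of $p_*$ disjoint from $\mathcal Z_2$. Hence $\mathcal Z_n$ is closed in $\Pi$.

A turn cannot be gained at the final zero of $x$, because $P<0$ there. It can be gained at the initial point only if $P=0$ and $Q\ge0$ there, and all such points of $\Pi$ lie in $\mathcal G$. Hence $\mathcal A_n$ is open and $F$ is continuous on it.

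Near the origin $P<0$. Points of $\Pi$ near the origin leave along $\gamma^+$, since $v$ stays positive while $W<0$. By Lemma 3 there is therefore a small ball $\mathcal N$ about the origin such that $\mathcal O=\mathcal N\cap\Pi$ satisfies $\mathcal O\subset\mathcal A_1$ and $F(\mathcal O)\subset\mathcal G$. The origin is a saddle with one unstable direction. So there is a smaller open ball $\mathcal N'$ such that a solution entering it with $x>0$ does one of three things:

- it tends to the origin with no further turn or zero;
- it has its next zero in $\mathcal N$, with no further turn;
- it follows $\gamma^+$, makes one more turn, and has its next zero in the mirror image of $\mathcal G$.

Thus every point near $\mathcal B_n$ is in $\mathcal B_n$, or is in $\mathcal A_n$ with $F\in\mathcal O$, or has $N=n+1$ and $F\in\mathcal G$. It follows that $\mathcal B_n$ is closed and contains the boundary of $\mathcal Z_n$.

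Call a path in $\Pi$ *good* if it joins $\mathcal O$ to $\mathcal G$. The segment from the origin to $g$, slightly shortened, is good. We claim that for $n=1,2$ every good path has a closed subpath in $\mathcal A_n$ whose image under $F$ is good.

The path starts in $\mathcal Z_n$ and ends outside it, so it has a first point in $\mathcal B_n$. Take the last earlier point that lies in $\mathcal Z_{n-1}$, and hence in $\mathcal B_{n-1}$. If there is none, then $n=1$, and we take the initial point. Between the two chosen points the path lies in $\mathcal A_n$. Near the earlier point $F\in\mathcal G$, and near the later one $F\in\mathcal O$. This proves the claim. By induction and nested intervals, every sequence $M_0,M_1,\dots$ is realized by a point $p$ with $F^j(p)\in\mathcal A_{M_j}$ for all $j\ge0$.

Let $\Omega$ be the set of $p\in\Pi$ whose iterates all lie in $\mathcal A_1\cup\mathcal A_2$ and whose solution has already spent time $0.18$ in $\mathcal T$. Then $F(\Omega)\subset\Omega$, and $\Omega$ realizes every sequence. No iterate lies in $\mathcal G$, and hence none lies in $\mathcal O$. So forward solutions from $\Omega$ avoid $\mathcal N'$, and the same holds for any limit point of $\Omega$.

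Such a limit point is not on the $z$-axis, is not in any $\mathcal B_n$, and by Lemma 4 is not on $I$. It therefore lies in one of the open sets $\mathcal A_n$, and $n$ must be 1 or 2. Repeating the argument for its iterates shows that $\Omega$ is compact.

The itinerary map is thus a continuous semiconjugacy from $F|_\Omega$ onto the one-sided shift on two symbols. It induces a semiconjugacy from $\bigcap_{j\ge0}F^j(\Omega)$ onto the two-sided shift. The return time is bounded on $\Omega$ by some $T$, so the flow has entropy at least $(\log2)/T$. ∎

## 3. The stable manifold of $p_0$

*Proof of Lemma 1.* A number $-\mu$ is an eigenvalue at $p_0$ when

$$\mu^3-\tfrac{41}3\mu^2+(\tfrac{88}3+c^2)\mu-20c^2=0.$$

The left side is negative at $\mu=41/3$, so there is a root $\mu>41/3$. The other two eigenvalues then have positive sum and product, and hence positive real parts.

Write the stable manifold as $v_*=-\mu X$, $u_*=u_0-\nu X$, where $\mu$ and $\nu$ are now functions of $X$. Put $m=(x+c)/2$. Then $\tau=(X\mu)_X-11$ and $\eta=(X\nu)_X$, and (2) gives

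$$\mu\tau=x(\nu-m),\qquad\mu\eta=\beta m+\alpha\nu.$$

With $d=c-8.8\in(-0.315,0)$, let

$$\bar\mu=13.96+0.345d+(0.093-0.008d)X-0.005X^2+0.00005X^3,$$
$$\bar\nu=13.5+1.13d+(0.293-0.008d)X+0.0003X^2+0.00004X^3.$$

Put $\bar\tau=(X\bar\mu)_X-11$ and $\bar\eta=(X\bar\nu)_X$. Define the residuals

$$S_1=\bar\mu\bar\tau-x(\bar\nu-m),\qquad S_2=\bar\mu\bar\eta-\beta m-\alpha\bar\nu.$$

Multiplying out gives $|S_1|\le0.06(1+|X|)$ and $|S_2|\le0.08(1+|X|)$ for $-c\le X\le6.3$. The error $e=(\mu-\bar\mu,\nu-\bar\nu)$ satisfies

$$\mu\,(Xe)_X=\begin{pmatrix}-\bar\tau&x\\-\bar\eta&\alpha\end{pmatrix}e-\begin{pmatrix}S_1\\S_2\end{pmatrix}.\tag{5}$$

Since $\bar\tau\ge0$ and $|x-\bar\eta|<8.4$, the symmetric part of the matrix is at most $6.9$. At $X=0$ this gives $|e|<0.02$. As long as $\mu\ge12.5$, it also gives

$$|X|\,\frac{d|e|}{d|X|}\le-0.44|e|+0.008(1+|X|).$$

Hence, on the whole interval $-c\le X\le6.3$,

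$$|e|\le0.02+0.006|X|,\qquad |\tau-\bar\tau|,\ |\eta-\bar\eta|\le0.03+0.014|X|.\tag{6}$$

The first bound keeps $\mu>12.5$, and the second follows from it by (5). In particular,

$$0\le\tau\le\min(0.53x,\ \eta/4),\qquad\eta\ge7.9,\qquad \mu\le14\ \text{ for }X\le0.\tag{7}$$

We also obtain the following lower bounds.

| $X$ | $-c$ | $-3.7$ | $-2.3$ | $3$ | $6.3$ |
|---|---|---|---|---|---|
| $\lvert v_*\rvert$ exceeds | 106.7 | 49.5 | 31 | 42 | 89 |

To go beyond $X=6.3$ we use a general inequality. Suppose $x$ decreases from $x_1$ to $x_2\ge c$, with $v=0$ at both ends and $Y=-U\ge0$ throughout. By (3), $11(x_1-x_2)=\int xW\,dt$ and $-Y'\ge\beta D$. Since $W=D-Y$,

$$11\beta(x_1-x_2)\le x_1\int(1-Y/D)^+\,|dY|.\tag{8}$$

Follow the branch with $x>c$ backward in time. While $v<0$, $Y$ grows at least linearly, so either $u$ becomes negative or $v$ first vanishes at some $x_1>c+6.3$. Suppose the latter. We have $W<0$ for $0<X\le6.3$, and $94\le Y\le252$ for larger $X$. Then (8), with $x_2=c$, gives

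$$190(x_1-8.8)\le158x_1(1-188/x_1^2).$$

This says that $32x_1^2-1672x_1+29704\le0$, which is impossible. ∎

The same inequality restricts the extrema of $x$. We mean by these the sign changes of $v$.

> (∗∗) While $0<x\le c+6.3$, a minimum that follows a maximum has $x<c$, and a maximum that follows a minimum has $x>c$.

Suppose that a maximum $x_1$ is followed by a minimum $x_2\ge c$, and let $D_1,D_2$ be the values of $D$ there. At the minimum $W\le0$, so $Y\ge D_2$. By (3), $Y\ge0$ throughout the fall. At the maximum $Y\le D_1$. The integral in (8) is then at most

$$\frac{(D_1-D_2)^2}{2D_1}\le\frac{x_1(x_1-x_2)}2.$$

So $x_1^2\ge22\beta>381$, a contradiction.

Suppose instead that a minimum $x_1$ is followed by a maximum $x_2\le c$. In the same way, $U\ge0$ during the rise, and $U$ falls by at most $D_2-D_1\le c(x_2-x_1)$. Hence

$$11(x_2-x_1)\le c\int|D|\,dt\le c^2(x_2-x_1)/\beta.$$

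This is false because $c^2<11\beta$.

## 4. Solutions that pass near $p_0$

*Proof of Lemma 2.* Put $\varepsilon_1=\tau-\eta/5$, $\varepsilon_2=\eta/5-\alpha$ and $\tilde x=x-(\alpha+\varepsilon_1)/5$. Then (4) becomes

$$a'=\varepsilon_1a-\tilde xQ,\qquad Q'=\eta a+\varepsilon_2Q.$$

This is nearly a rotation along ellipses $a^2+JQ^2=\text{const}$, where

$$J(x)=\frac{x-0.6}{13.5+1.13d+0.59X}\qquad(X\ge-3.7).$$

We take $J$ constant for $X\le-3.7$. The function $J$ is nondecreasing, and

$$0.38\le J(c-3.7)\le0.4,\qquad J(c-2.3)\le0.49,\qquad 0.599\le J(c)\le1.267\,J(c-2.3),$$
$$J(c+3)\le0.734,\qquad J(c+6.3)\le0.843.$$

Let $j(t)\ge0.38$ be a weight with $(j-J)aQ\le0$. Except in Step 2 below, $j=J(x)$. Put $H=(a^2+jQ^2)^{1/2}$ and $G=H/\sqrt j$, so that $|P|\le\sqrt{j+0.04}\,G$. Differentiation gives

$$G'\le\Lambda G\ \text{ while }j'\ge0,\qquad H'\le\Lambda H\ \text{ while }j'\le0,\tag{9}$$

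where

$$\Lambda=\max(\varepsilon_1,\varepsilon_2)+\frac{|J\eta-\tilde x|}{2\sqrt j}.$$

For $-3.7\le X\le6.3$, (6) yields

$$\varepsilon_1\le0.3+0.069X+0.017|X|-0.014X^2,\qquad\varepsilon_2\le0.04+0.117X+0.007|X|,$$
$$|J\eta-\tilde x|\le0.05+0.026|X|-0.008X.$$

The polar angle $\psi$ of $(a,\,0.85Q)$ satisfies

$$\psi'\ge\min(0.85\eta,\ \tilde x/0.85)-\tfrac12|\varepsilon_1-\varepsilon_2|.$$

This is at least $9+1.2X$ on $[-3.7,0]$, at least $9+1.15X$ on $[0,3]$, and at least $11.3+0.4X$ on $[3,6.3]$. Consequently

$$\Lambda\le0.043\,\psi'\quad(-3.7\le X\le3),\qquad\Lambda\le0.07\,\psi'\quad(-3.7\le X\le6.3).\tag{10}$$

Between consecutive zeros of $P$ the angle increases by $\pi$. The corresponding growth factors in (9) are at most $1.145$ and $1.247$.

For $X\le-3.7$, put $\ell=-3.7-X$. There (6) yields

$$\Lambda\le0.05+0.37\ell,\qquad\varepsilon_1\le-0.1,\qquad\varepsilon_2\le-0.35,\qquad J\eta-\tilde x\ge-0.18.\tag{11}$$

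The last three bounds show that $H'\le0$ in this range when $aQ\le0$.

We now follow the solution. Recall that $x'=P+v_*(x)$. By (∗∗), minima of $x$ occur only while $P<0$. Maxima occur only while $P>0$, with the possible exception of the first extremum.

*Step 1: from $x=0$ to $X=-3.7$.* Initially $G\le G_0<33.5$. While $G\le37$ we have $|P|\le24.6$, and so $x'\ge24.9+11\ell$. By (9) and (11), $\log G$ increases by at most

$$\int_0^{5.1}\frac{0.05+0.37\ell}{24.9+11\ell}\,d\ell<0.09.$$

Thus the solution reaches $X=-3.7$ with $x$ increasing and $G\le1.1G_0<37$. It may by now have completed some of the steps below. If so, we omit them, since this state satisfies the starting bounds of every step.

We also record that $\zeta=Q/P$ satisfies

$$\zeta'=\eta-(\alpha+\tau)\zeta+x\zeta^2.\tag{12}$$

In case (ii), $\zeta>-1/3$ initially, and $\zeta'\ge7.9$ while $\zeta\le0$. While $P<0$ we have $x'\le14|X|$, so reaching $X=-3.7$ takes time at least $0.059$. Hence in case (ii) the solution has left the quadrant $P<0<Q$ before Step 1 ends.

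*Step 2: $P<0$, before any turn.* Here $x<c$. We choose the weight as follows.

- While $Q>0$, take $j=J(x)$ until $X=-2.3$, and $j=J(c)$ afterwards.
- While $Q\le0$ and $a\le0$, take $j=J(\min(x,c-2.3))$.
- While $a>0$, take $j=J(c)$.

The estimates below keep $|P|<30$, so $x$ increases whenever $X\le-2.3$. Thus $j$ is nondecreasing, except for a drop at $Q=0$. That drop multiplies $G$ by at most $1.126$. At the end of the step $P=0$ and $a=-Q/5$, so returning to $j=J(x)$ multiplies $G$ by at most $1.02$.

In case (ii) the first drop does not occur, and $\psi$ increases by at most $1.81$. So in the two cases $G$ is at most

$$28\cdot1.1\cdot1.126\cdot1.145\cdot1.02<41,\qquad 33.5\cdot1.1\cdot1.081\cdot1.02<41.$$

*Step 3: $P>0$, up to the first turn.* Now $x$ rises, and may then fall. During the rise $G\le47$. At $X=3$ we would have $P\le41.4<|v_*|$, so $X<3$. Throughout the step $H\le40.3$.

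*Step 4: $P<0$, after the first turn.* Here $x$ may finish its rise, then fall, then rise again. Up to the minimum, (9) gives $H\le46.2$, and so $|P|\le48.6$. This is less than $v_*$ at $X=-3.7$, so $X>-3.7$. At the end of the step $G\le46.2/\sqrt{0.38}<75$.

*Step 5: $P>0$, up to the second turn.* As in Step 3, $G\le93.6$ during the rise. At $X=6.3$ we would have $P<88<|v_*|$, so $X<6.3$. Throughout the step $H\le86$.

*Step 6: $P<0$, after the second turn.* If $x$ has a minimum, it increases for the rest of the step, so we need only follow the solution until then. While $Q\ge0$, $\psi$ increases by at most $1.34$. By (9)–(11), $|P|\le|a|\le H\le94.6$.

Once $Q\le0$, we have $\zeta\ge0$ and $(\log|P|)'=\tau-x\zeta$. By (7), this is at most $\frac14\eta(1-\zeta/0.53)$ for $\zeta\le0.53$, and is negative for larger $\zeta$. By (12), $\zeta'\ge0.68\eta$ for $\zeta\le0.53$. So $\log|P|$ increases by less than $0.1$, and $|P|<105<v_*(0)$. Therefore $x$ can neither vanish nor tend to zero during this step.

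By (∗), every step ends in finite time. After Step 6 we have $P>0$, so $x$ stays away from zero until the third turn, which exists by (∗). ∎

## 5. The first loop of $\gamma^+$

*Proof of Lemma 3.* Let $\lambda>0$ satisfy $\lambda^2+11\lambda=K$, and write

$$\epsilon=1/\lambda=0.0846-0.0042\delta.$$

Then $0<\delta<1$. A dot denotes differentiation with respect to $\lambda t$.

For the first part of the loop, put

$$\sigma=\frac v{\lambda x},\qquad\theta=1-\sigma,\qquad\tfrac12x^2=\lambda^2\theta A,\qquad u=\lambda^2\theta B,\qquad n=A+B-1-11\epsilon-\sigma.$$

Equations (2) become

$$\dot\theta=n\theta,\qquad\dot A=(2\sigma-n)A,\qquad\dot B=\epsilon(\beta A-\alpha B)-nB.$$

Near the origin on $\gamma^+$, both $u$ and $\theta$ are asymptotic to positive multiples of $x^2$. So $A$ and $B$ have limits as $t\to-\infty$, and $n\to2$. We use these variables until $\sigma=-1$.

For the rest of the loop we use $\xi=x/\lambda$, $V=-v/\lambda^2$ and $w=u/\lambda^2$. These satisfy

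$$\dot\xi=-V,\qquad\dot V=-11\epsilon V+\xi(w+\tfrac12\xi^2-1-11\epsilon),\qquad\dot w=\epsilon(\tfrac12\beta\xi^2-\alpha w).$$

We compare $A,B$ with polynomials $\bar A,\bar B$ in $\sigma$, and $V,w$ with polynomials $\bar V,\bar w$ in $\xi/0.6-1$. Their coefficients are affine in $\delta$ and are given in the table. They come from fitting approximate solutions, but only the listed values matter for the proof.

| | $\delta$ | degree 0 | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|---|---|
| $\bar A$ | 0 | 1.4046 | 1.4068 | 0.2278 | −0.0968 | 0.0200 | 0.0115 |
| | 1 | 1.4174 | 1.4194 | 0.2301 | −0.0991 | 0.0200 | 0.0115 |
| $\bar B$ | 0 | 1.7181 | 0.3143 | −0.0965 | 0.0276 | 0.0055 | −0.0115 |
| | 1 | 1.6589 | 0.2993 | −0.0936 | 0.0272 | 0.0055 | −0.0115 |
| $\bar V$ | 0 | 1.0964 | 0.2835 | −0.1876 | −0.0428 | −0.0148 | −0.0064 |
| | 1 | 1.1152 | 0.2682 | −0.1807 | −0.0425 | −0.0146 | −0.0061 |
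| $\bar w$ | 0 | 2.5871 | 0.1747 | −0.1544 | −0.0166 | −0.0123 | −0.0037 |
| | 1 | 2.5162 | 0.1552 | −0.1430 | −0.0183 | −0.0103 | −0.0037 |

Put $\bar n=\bar A+\bar B-1-11\epsilon-\sigma$, $\hat A=\bar A-\theta\bar A_\sigma$ and $\hat B=\bar B-\theta\bar B_\sigma$. The residuals are

$$\mathcal R_1=2\sigma\bar A-\bar n\hat A,\qquad\mathcal R_2=\epsilon(\beta\bar A-\alpha\bar B)-\bar n\hat B,$$
$$\mathcal R_3=\bar V(\bar V_\xi-11\epsilon)+\xi(\bar w+\tfrac12\xi^2-1-11\epsilon),\qquad\mathcal R_4=\bar V\bar w_\xi+\epsilon(\tfrac12\beta\xi^2-\alpha\bar w).$$

Each has degree nine. Their coefficients in the Chebyshev polynomials $T_0,\dots,T_9$ are as follows, rounded in units of $10^{-5}$.

| | $\delta$ | $T_0$ | $T_1$ | $T_2$ | $T_3$ | $T_4$ | $T_5$ | $T_6$ | $T_7$ | $T_8$ | $T_9$ |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $\mathcal R_1$ | 0 | 0 | −13 | 0 | 12 | 3 | 12 | −257 | 3 | 3 | −1 |
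| | 1 | −35 | 16 | −22 | 48 | −15 | 55 | −263 | 3 | 3 | −1 |
| $\mathcal R_2$ | 0 | −4 | 6 | 28 | 19 | 26 | 52 | 126 | 26 | −5 | 1 |
| | 1 | 41 | −46 | 26 | 12 | 25 | 56 | 122 | 27 | −6 | 1 |
| $\mathcal R_3$ | 0 | −16 | −24 | −34 | −11 | 15 | 155 | 69 | 9 | 1 | 0 |
| | 1 | 7 | −15 | 10 | −1 | −5 | 158 | 64 | 9 | 1 | 0 |
| $\mathcal R_4$ | 0 | −12 | −18 | 4 | −8 | 18 | 141 | 49 | 6 | 1 | 0 |
| | 1 | −9 | 22 | 0 | −7 | 38 | 123 | 45 | 5 | 1 | 0 |

Each residual is quadratic in $\delta$, and its $\delta^2$ coefficient involves only the differences between paired rows of the first table. Summing absolute values of these differences bounds the four $\delta^2$ coefficients by $0.0005$, $0.0041$, $0.0021$ and $0.0052$. Since $|T_k|\le1$ on $[-1,1]$, we obtain

$$|\mathcal R_i|\le r:=0.0035+0.002\delta\qquad(|\sigma|\le1,\ \ 0\le\xi\le1.2).$$

The remaining bounds on the polynomials need only be checked at $\delta=0$ and $\delta=1$.

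*From $\sigma=1$ to $\sigma=0$.* The errors $e_1=A-\bar A$ and $e_2=B-\bar B$ satisfy

$$\dot e_1=\mathcal R_1-(n-2\sigma+\hat A)e_1-\hat Ae_2,\qquad\dot e_2=\mathcal R_2+(\epsilon\beta-\hat B)e_1-(n+\epsilon\alpha+\hat B)e_2.$$

Here $\bar n\ge1.19+0.71\sigma$, $\hat A\ge2.35\sigma-0.003$ and $1.35\le\hat B\le1.96$. So in the box $|e_1|\le r$, $|e_2|\le r/2$ we have

$$n-2\sigma+\hat A-\tfrac12|\hat A|>1,\qquad\tfrac12(n+\epsilon\alpha+\hat B)-|\epsilon\beta-\hat B|>1.$$

The box is therefore positively invariant. The limit of $(e_1,e_2)$ as $t\to-\infty$ solves the same equations with zero left sides, $\sigma=1$ and $n=2$. The same inequalities place that limit in the interior of the box. Hence the solution stays in the box until $\sigma=0$.

*From $\sigma=0$ to $\sigma=-1$.* The products $E_i=\theta e_i$ satisfy

$$\dot E_1=\theta\mathcal R_1+(2\sigma-\hat A)E_1-\hat AE_2,\qquad\dot E_2=\theta\mathcal R_2+(\epsilon\beta-\hat B)E_1-(\epsilon\alpha+\hat B)E_2.$$

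Here $|\hat A|\le|\sigma|+0.4$, $0.27\le\hat B\le\epsilon\beta$ and $\theta\bar n\ge1.19$. So $E=\max|E_i|$ satisfies $\dot E\le0.8E+\theta r$, and $\dot\theta\ge1.146$ while $E\le4r$. Integrating over $1\le\theta\le2$, starting from $E\le r$, gives $E\le3.9r$.

*From $\sigma=-1$ to $x=0$.* At $\sigma=-1$ we have $V=\xi$. Also $\xi$ is within $3.43r$ of $\xi_0=2\sqrt{\bar A(-1)}$, which lies in $[1.150,1.159]$. At $\xi_0$, the values $\bar V$ and $\bar w$ are within $0.0005$ of $\xi_0$ and $2\bar B(-1)$, respectively. On $[1.13,1.18]$ we have $|\bar V_\xi|\le0.47$ and $|\bar w_\xi|\le0.39$.

Thus $e_3=V-\bar V$ and $e_4=w-\bar w$ are initially at most $5.4r$ in absolute value. They satisfy

$$\dot e_3=\mathcal R_3+(\bar V_\xi-11\epsilon)e_3+\xi e_4,\qquad\dot e_4=\mathcal R_4+\bar w_\xi e_3-\epsilon\alpha e_4.$$

On $[0,1.18]$, both $\xi+\bar V_\xi-11\epsilon$ and $|\bar w_\xi|-\epsilon\alpha$ are at most $\max(0.17,\ 0.56-0.8\xi)$. While $|e_3|\le10r$, we have $V\ge0.62+0.75\xi$ for $\xi\le0.5$, and $V\ge1$ for $\xi\ge0.5$. So $\xi$ reaches zero within scaled time $1.32$, and the growth rate integrates to at most $0.38$. Hence

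$$|e_3|,\ |e_4|\le e^{0.38}(5.4+1.32)r<10r.$$

*The position of $g$.* We compare the point just found with $p_*$, using (6). All entries below refer to $x=0$.

| $R$ | $\lambda^2\bar V$ | $\lambda^2\bar w$ | error $10r\lambda^2$ | $c\bar\mu$ | $u_0+c\bar\nu$ | error $c(0.02+0.006c)$ |
|---|---|---|---|---|---|---|
| 28 | 92.36 | 316.94 | 4.93 | 107.34 | 324.23 | 0.61 |
| 30 | 107.19 | 342.96 | 8.25 | 111.85 | 347.29 | 0.64 |

The second derivative with respect to $R$ is less than $0.13$ in absolute value for $\lambda^2\bar V$, and less than $0.05$ for the other quantities. So linear interpolation in $R$ adds less than $0.2$ to the error in $P$ or $Q$. At $g$, therefore,

$$-20.8\le P\le4.5,\qquad-13.5\le Q\le4.8,\qquad Q-P\le19.2.$$

If $P\ge-14.4$, these give $G_0<26$. Otherwise they give $3Q<-P$ and $G_0<33.3$. Hence $g\in\mathcal G$.

*The number of turns.* We have shown that $x$ rises to a single maximum and then falls to zero. During the rise, a zero of $P$ must have $x<c$. There $u<u_0<u_*$ by (2), so this zero is not a turn.

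At the maximum, the bounds on $A$ and $B$ give $x>c$ and $u>u_0$, so $P>0$. During the fall, a zero of $P$ must have $x>c$. There $u>u_0>u_*$ by (3), so every such zero is a turn. Since $P<0$ at the end, there is exactly one. ∎

## 6. A trapping region

*Proof of Lemma 4.* Put $h=\frac{12}{13}K+12$ and

$$L=\tfrac12\left(v+\tfrac{28}3x\right)^2+50z^2+\tfrac1{26}u^2-\tfrac12\left(K+\tfrac{28}3\right)x^2-hu.$$

Direct differentiation gives

$$L'+\alpha L=-\tfrac13v^2-\tfrac8{27}x^2-\tfrac{56}{39}u^2.\tag{13}$$

So $\mathcal T=\{L\le0,\ u\ge0\}$ is positively invariant and contains $\gamma^+$. At $x=0$ we have $L=\frac12v^2+\frac7{13}u^2-hu$, which is convex.

In $\mathcal T$ we have $50z^2\le(K+\frac{28}3)\,10z$. Hence $W\le309$ and $x^2\le1198$, and $\mathcal T$ is compact. By Sturm comparison for $x''+11x'+Wx=0$, zeros of $x$ are at least $\pi/\sqrt{309-30.25}>0.18$ apart.

Suppose that a solution is at $(0,v_1,u_1)\in I$ at time $0$ and lies in $\mathcal T$ during $[-0.18,0]$. The bounds for $p_*$ in the last table of §5 give

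$$u_1>349,\qquad v_1^2\le34u_1,\qquad K+30.25\le0.86u_1,\qquad L(0)>-0.17u_1^2.\tag{14}$$

For the last inequality, note that $-L(0)/u_1^2$ decreases as $u_1$ increases, so it suffices to check $Q=26$.

Put $\phi(t)=e^{-\alpha t}u(-t)/u_1$. As long as $u\ge0.86u_1$ we have $W\ge30.25$, and so $|x(-t)|\le v_1te^{5.5t}$. By (2), for $t\le0.12$,

$$\phi(t)\ge1-\tfrac{26}3\cdot34\int_0^t\vartheta^2e^{25\vartheta/3}\,d\vartheta\ge f(t):=1-99t^3e^{6.5t}.$$

The function $e^{\alpha t}f$ is log-concave and exceeds $0.86$ at $t=0$ and at $t=0.12$. So this estimate holds on all of $[0,0.12]$.

The function $e^{\alpha t}f^2$ is also log-concave. At $t=0,\ 0.04,\ 0.08,\ 0.1,\ 0.12$ it is at least $1,\ 1.09,\ 1.03,\ 0.85,\ 0.54$. Taking geometric means on the four intervals shows that its integral over $[0,0.12]$ exceeds $0.116$.

Finally, $\phi(0.12)>0.626$, and $\phi'\ge-22$ for $t\ge0.12$ because $x^2\le1198$. This adds more than $0.005$ to the integral of $e^{\alpha t}\phi^2$. By (13),

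$$L(0)\le-\tfrac{56}{39}u_1^2\int_0^{0.18}e^{\alpha t}\phi^2\,dt<-0.173u_1^2,$$

which contradicts (14). ∎

The return map $F$ is a smooth local diffeomorphism near the compact invariant set found in §2, and has positive entropy on it. By Katok's theorem [6] it therefore has a hyperbolic horseshoe nearby. Hence (1) has infinitely many periodic solutions and positive entropy for all $(s,q,R)$ in a neighborhood of the segment in Theorem 1. Whether Tucker's attractor can also be obtained without a computer remains open.
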